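\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Defining the bounded jump}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\es}{\emptyset}
\newcommand{\res}{\upharpoonright}
\newcommand{\rres}{\upharpoonright\!\!\upharpoonright}
\newcommand{\conv}{\!\downarrow}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dg}[1]{\mathbf{#1}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\maketitle

\begin{abstract}
We show that the bounded jump of Anderson and Csima is first-order definable, without parameters, in the partial order of the bounded Turing ($bT$) degrees. Indeed, the $bT$ degrees and the truth-table degrees are each biinterpretable with second-order arithmetic. For the truth-table degrees the result is local: it holds in every Turing ideal containing $\es'$. In particular, the truth-table degrees of the $\Delta^0_2$ sets are rigid and biinterpretable with first-order arithmetic. It follows that Turing reducibility is definable in the truth-table degrees, which answers a question of Anderson. We also prove that the truth-table degrees and the $bT$ degrees are not elementarily equivalent.
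\end{abstract}

\section{Introduction}

When we pass from sets of natural numbers to their degrees, we keep only a partial order. A basic problem in computability theory is to determine what can be recovered from this order. The jump is the usual test case, since it is defined in terms of programs and makes no mention of the ordering.

We consider two reducibilities. A set $A$ is bounded Turing reducible to $B$, written $A\leq_{bT}B$, if $A$ can be computed from $B$ with a computable bound on the use. This is also called weak truth-table reducibility. If the functional can be chosen total on all oracles, then $A$ is truth-table reducible to $B$, written $A\leq_{tt}B$.

Anderson and Csima \cite{AC} introduced the bounded jump $A^b$ as a jump suited to the $bT$ degrees. They showed that it is strictly increasing and order preserving, that its iterates are complete for the levels $\omega^n$ of the Ershov hierarchy, and that it satisfies Shoenfield inversion. They asked which other major theorems about the Turing jump carry over. Later work has studied bounded low and bounded high sets \cite{ACL}, and Ng and Yu \cite{NgYu} showed that Sacks inversion fails.

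One of the deepest theorems about the Turing jump is that it is definable from the order, as shown by Shore and Slaman \cite{ShSl}. Slaman and Woodin \cite{SW} proved that the Turing degrees are biinterpretable with second-order arithmetic if and only if they are rigid, and OpenAI \cite{OAI} recently proved rigidity. For the Turing degrees of the $\Delta^0_2$ sets, Slaman and Soskova \cite{SlSo} obtained biinterpretability with first-order arithmetic using parameters. As far as we know, it is still open whether that structure is rigid.

Less has been known for strong reducibilities. Methods for coding in them were developed by Nerode and Shore \cite{NS} and by Mytilinaios and Slaman \cite{MS}. Anderson \cite{And} proved that every automorphism of the $tt$ degrees fixes a cone. He observed that the Slaman--Woodin coding does not adapt directly to this setting, and asked whether $\leq_T$ is definable in the $tt$ degrees. Kjos-Hanssen \cite{KH} showed that an automorphism of the $tt$ or $bT$ degrees is trivial if it is induced by a Baire measurable function.

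In this paper we prove that the bounded jump is definable in the $bT$ degrees (Corollary \ref{cor:jump}). We do so by finding all the definable relations. A relation on the $bT$ degrees, or on the $tt$ degrees, is definable without parameters exactly when it is induced by a degree invariant relation definable in second-order arithmetic (Theorem \ref{thm:main}). For $bT$ the corresponding statement holds in every jump ideal. For $tt$ it holds in every Turing ideal containing $\es'$. So the $tt$ degrees of the $\Delta^0_2$ sets have the property that is sought for their Turing degrees: they are biinterpretable with first-order arithmetic without parameters.

We take two ideas from \cite{OAI} and \cite{KH}. A set can be recovered by iterating a few reductions that come from group identities, and auxiliary generic sets can then be removed by cone avoidance. Those arguments start from a Borel or Baire measurable function inducing the automorphism, and use sets that are very generic for that function. Among the $\Delta^0_2$ sets, no such function or sets are available. Our main new tool, Lemma \ref{lem:transfer}, replaces the function by a many-valued one that is read off from finitely many inequalities between degrees. For $tt$ it needs only $1$-genericity. To find generics that are low enough we adapt the pairs which Kalimullin \cite{Kal} used to define the enumeration jump.

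\section{Notation}

For background see Odifreddi \cite{Odi} and Soare \cite{Soare}. We identify a set with its characteristic function, and write $A\res n$ for the string of its first $n$ bits. We write $A+B$ for the bitwise sum modulo $2$. With $A\rres x=\{n\in A\mid n\leq x\}$, the bounded jump is
$$A^b=\{x\mid \exists i\leq x\,[\varphi_i(x)\conv\ \wedge\ \Phi_x^{A\rres\varphi_i(x)}(x)\conv]\}.$$
By \cite{AC}, $A\leq_{bT}B$ implies $A^b\leq_{tt}B^b$, and $A^b\leq_T A\oplus\es'$.

The letters $r$ and $s$ stand for $tt$ or $bT$. An \emph{$r$-functional} is a Turing functional whose use on all oracles is bounded by one computable function, and which is total on all oracles if $r=tt$. These are uniformly closed under composition. We write $\Phi(A,B)$ for $\Phi(A\oplus B)$.

For each $r$ we fix a list $\Theta_0,\Theta_1,\ldots$ that includes the $r$-functionals. For $tt$, $\Theta_e(A)(n)$ evaluates on $A$ the truth-table condition coded by $\varphi_e(n)$. For $bT$, $\Theta_{\langle e,i\rangle}(A)(n)=\Phi_e^{A\rres\varphi_i(n)}(n)$. If $\Theta_e(A)$ is total then $\Theta_e(A)\leq_r A$. Moreover, $A\oplus\es'$ can decide whether $\Theta_e(A)(n)$ converges, and can find an initial segment of $A$ that forces the outcome.

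A \emph{Turing ideal} is a nonempty class of sets closed under $\oplus$ and downward under $\leq_T$. It is a \emph{jump ideal} if it is also closed under the Turing jump. We let $\D_r(\I)$ be the partial order of the $r$-degrees of sets in the Turing ideal $\I$, and write $\D_r$ when $\I=2^\omega$. Degrees are written in boldface, with $\dg a$ the degree of $A$. We let $(\omega,\I)$ be the structure of second-order arithmetic with set variables ranging over $\I$.

\begin{definition} A Turing ideal is \emph{$tt$-suitable} if it contains $\es'$, and \emph{$bT$-suitable} if it is a jump ideal. \end{definition}

In both cases the ideal is closed under the bounded jump.

An \emph{array} is an element $V$ of $2^{\omega\times\omega}$. Its entry in column $n$ and row $j$ is $V(n,j)$, and $V_n$ is its $n$-th column. For $S\subseteq\omega$, we obtain $V|S$ by changing to zero all columns with index outside $S$.

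\section{Generic sets}

We work with an oracle $O$, which is either $\es$ or $\es'$. Whenever $bT$ reducibility is involved we take $O=\es'$. We say $X$ is \emph{generic over $B$} if it is $1$-generic relative to $B\oplus O$, and \emph{generic} if it is generic over $\es$. We use the following standard facts.

\begin{enumerate}
\item[(G1)] $X\oplus Y$ is generic iff $Y$ is generic and $X$ is generic over $Y$ (Yu \cite{Yu}, relativized to $O$). Computable homeomorphisms preserve genericity.
\item[(G2)] If $X$ is $1$-generic then $X'\equiv_T X\oplus\es'$, and the two halves of $X$ form a minimal pair in the Turing degrees.
\item[(G3)] If $\es'\not\leq_T B$ then $B\oplus\es'$ computes a set that is $1$-generic relative to $B$. This is the relativization of the fact that every noncomputable c.e.\ set computes a $1$-generic \cite{Soare}.
\end{enumerate}

We first note that a reduction which works at a generic set also works nearby.

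\begin{lemma}\label{lem:persist} Let $X$ be generic over $B$, and let $\Phi$ and $\Psi$ be $r$-functionals such that $\Phi(X,B)$ and $\Psi(X,B)$ are total and equal. Then $\Phi(x,B)$ and $\Psi(x,B)$ are total and equal for all $x$ in some neighborhood of $X$. \end{lemma}
\begin{proof} Consider the strings $\sigma$ for which there is an $n$, with both use bounds at most $|\sigma|$, such that $\Phi(\sigma,B)(n)$ and $\Psi(\sigma,B)(n)$ disagree or one of them diverges. This set is c.e.\ in $B\oplus O$, since divergence can only occur when $r=bT$. No initial segment of $X$ lies in it, so some initial segment of $X$ has no extension in it. \end{proof}

\begin{lemma}\label{lem:meet} Let $X$ be generic over $B$, and let $A_0,A_1\leq_r B$.
\begin{enumerate}
\item If $\dg a_0\leq\dg a_1\vee\dg x$ then $\dg a_0\leq\dg a_1$.
\item If $\dg a_0\wedge\dg a_1=\dg a$ then $(\dg a_0\vee\dg x)\wedge(\dg a_1\vee\dg x)=\dg a\vee\dg x$.
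\end{enumerate}\end{lemma}
\begin{proof} For the first part, Lemma \ref{lem:persist} lets us replace $X$ by a finite set.

For the second, suppose $W=\Phi_0(X,A_0)=\Phi_1(X,A_1)$. Let $\sigma\subset X$ be such that the second equation holds for all $x\supset\sigma$, and let $u(n)\geq|\sigma|$ be a computable bound on both uses. The set
$$\{\langle n,\tau\rangle\mid \tau\supseteq\sigma,\ |\tau|=u(n),\ \Phi_0(\tau,A_0)(n)=1\}$$
is $r$-reducible to both $A_0$ and $A_1$, so its degree is below $\dg a$. Its join with $X$ $tt$-computes $W$. \end{proof}

\begin{cor}\label{cor:indep} Let $G_0\oplus G_1\oplus G_2$ be generic and let $C\leq_T O$. Then
$$(\dg c\vee\dg g_0\vee\dg g_1)\wedge(\dg c\vee\dg g_0\vee\dg g_2)=\dg c\vee\dg g_0\quad\text{and}\quad \dg g_1\not\leq\dg c\vee\dg g_0\vee\dg g_2.$$ \end{cor}
\begin{proof} By (G1), $G_1$ is generic over $C\oplus G_0\oplus G_2$. This gives the second statement, and the first follows from Lemma \ref{lem:meet}(1). \end{proof}

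Next we write an arbitrary set as a sum of two generics.

\begin{lemma}\label{lem:sum} Suppose $(B\oplus O)'$ and $Z$ belong to a Turing ideal $\I$. Then there is a $G\in\I$ such that $G$ and $G+Z$ are both generic over $B$. Given $Y\in\I$ with $Y\not\leq_r Z$, we can also arrange that $Y\not\leq_r Z\oplus G$. \end{lemma}
\begin{proof} We build $G$ by finite extensions, computably in $(B\oplus O)'\oplus Z\oplus Y$. The genericity requirements for $G$ are met as usual. Those for $G+Z$ are met by adding $Z$ to the current string, extending, and adding $Z$ again. To ensure $\Theta_e(Z,G)\neq Y$, let $\sigma$ be the current string. Since $Y\not\leq_r Z$, there is an $n$ at which $\Theta_e(Z,\sigma0^\omega)$ diverges or differs from $Y$. We find such an $n$ and append enough zeros to $\sigma$ to force this outcome. \end{proof}

\section{Turing reducibility}\label{sec:turing}

In this section $r=tt$, and all sets and degrees come from a Turing ideal $\I$ containing $\es'$. We show that the order alone can often recognize Turing reducibility. The definition below is modeled on the one Kalimullin \cite{Kal} gave for the enumeration degrees.

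\begin{definition} We call $(\dg a,\dg b)$ a \emph{Kalimullin pair over $\dg c$} if $(\dg x\vee\dg a)\wedge(\dg x\vee\dg b)=\dg x$ for all $\dg x\geq\dg c$. We say $\dg a$ is \emph{slow over $\dg c$} if there is a $\dg b\not\leq\dg c$ such that $(\dg a,\dg b)$ is a Kalimullin pair over $\dg c$. \end{definition}

\begin{prop}\label{prop:slow} If $\dg z$ is below a join of three degrees that are slow over $\dg c$, then $Z\leq_T C$. The converse holds when $\es'\leq_T C$. \end{prop}

We first describe the pairs in terms of sets. A \emph{selector} for $(A,B)$ is a function whose value at each $n$ is either $(0,A\res n)$ or $(1,B\res n)$.

\begin{lemma}\label{lem:selector} $(\dg a,\dg b)$ is a Kalimullin pair over $\dg c$ iff $C$ $tt$-computes a selector for $(A,B)$. \end{lemma}
\begin{proof} Suppose there is such a selector, and $W=\Phi(X,A)=\Psi(X,B)$ with both uses bounded by $u$. To find $W(n)$ from $X\oplus C$, we evaluate the selector at $u(n)$ and run the corresponding functional. So $W\leq_{tt}X\oplus C$.

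Now suppose there is no such selector. We build $X\colon 2\times 2^{<\omega}\to 2$ with $X(0,A\res n)=X(1,B\res n)$ for all $n$. Let $W(n)$ be this common value. Then $W\leq_{tt}X\oplus A$ and $W\leq_{tt}X\oplus B$, so it suffices to make $W\not\leq_{tt}X\oplus C$ and $X\in\I$.

At stage $e$, suppose $X$ has been defined on the strings of length less than $m$. For $n\geq m$, an \emph{$n$-extension} is a total extension $x$ of this finite function which vanishes on all strings of length at least $m$, except possibly those of length $n$. If $\Theta_e$ is defined at $n$, let $P_n$ be the set of pairs $(\alpha,\beta)\in 2^n\times 2^n$ such that
$$x(0,\alpha)=x(1,\beta)\ \Rightarrow\ \Theta_e(x,C)(n)=x(0,\alpha)$$
for every $n$-extension $x$. Two members of $P_n$ cannot differ in both coordinates, since some $n$-extension would then be $1$ on the first pair and $0$ on the second. Hence all members of $P_n$ have the same first coordinate, or all have the same second coordinate.

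If $P_n$ were defined and contained $(A\res n,B\res n)$ for every $n\geq m$, then $C$ would $tt$-compute a selector. So we can search, using $A\oplus B\oplus C\oplus\es'$, for an $n$ where this fails. If $\Theta_e$ is undefined at $n$ we do nothing. Otherwise we take an $n$-extension showing that $(A\res n,B\res n)\notin P_n$, and copy it into $X$ beyond level $n$ and beyond the use. In either case $\Theta_e(X,C)\neq W$. We end the stage by adding a level of zeros. \end{proof}

For the converse in the proposition we cut $Z$ into intervals, each so long that $C$ has time during it to compute what came before. This is Ladner's method of looking back \cite{Lad}.

\begin{proof}[Proof of Proposition \ref{prop:slow}] Let $\dg a$ be slow over $\dg c$, with witness $\dg b$. Since $B\not\leq_{tt}C$, the selector returns an initial segment of $A$ infinitely often. So $A\leq_T C$, which proves the first statement.

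Now let $Z\oplus\es'\leq_T C$. We run one computation with oracle $C$, divided into stages. Stage $j$ begins at step $t_j$ and occupies the steps in $I_j=[t_j,t_{j+1})$. It computes $Z\res t_j$ and a bit $B(t_j)$, chosen to differ from $\Theta_{\lfloor j/3\rfloor}(C)(t_j)$ if the latter is defined. All other bits of $B$ are zero. For $i$ modulo $3$, let $Z_i$ and $B_i$ be the intersections of $Z$ and $B$ with $\bigcup_{j\equiv i}I_j$. These sets are computable in $C$, and no $B_i$ is $tt$-reducible to $C$.

Simulating $n$ steps of the computation is a $tt$-procedure. It gives us the $j$ with $n\in I_j$, together with $t_0,\ldots,t_j$, $B\res t_j$, and (if $j>0$) $Z\res t_{j-1}$. If $j\equiv i+2$ we therefore know $Z_i\res n$, and otherwise we know $B_{i+2}\res n$. By Lemma \ref{lem:selector} each $\dg z_i$ is slow over $\dg c$. Finally, $Z=Z_0\cup Z_1\cup Z_2$. \end{proof}

\section{Invariant degrees}

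We now develop a way of coding sets that keeps track of their exact $r$-degree. We use four linear operators on arrays, each acting on the columns separately. Let $I$ be the identity, and let
\begin{align*}
(Rv)(n,j)&=v(n,j-1)\text{ if $j>0$, and $0$ otherwise},\\
(Lv)(n,j)&=v(n,j+1),\\
(Pv)(n,j)&=v(n,j)\text{ if $j=2^{\langle n,i\rangle}$ for some $i$, and $0$ otherwise}.
\end{align*}
Fix arrays $V$ and $\tilde V$. For $T\in\{I,R,L,P\}$ let $\dg d_T$ be the degree of $TV+\tilde V$. Let $\dg v_{\neg n}$ be the degree of $V|(\omega\setminus\{n\})$.

\begin{definition} A degree $\dg w\leq\dg x\vee\dg v$ is \emph{invariant over $\dg x$} if there is a $\tilde{\dg w}\leq\dg x\vee\tilde{\dg v}$ such that
$$\dg w\leq\dg x\vee\tilde{\dg w}\vee\dg d_I\quad\text{and}\quad\tilde{\dg w}\leq\dg x\vee\dg w\vee\dg d_T\ \text{ for each $T\in\{I,R,L,P\}$}.$$
We say \emph{invariant} for invariant over $\dg 0$. \end{definition}

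If $S\leq_r X$ then the degree of $V|S$ is invariant over $\dg x$, with witness the degree of $\tilde V|S$. This holds for any $V$ and $\tilde V$, because $T(V|S)=(TV)|S$. We show that for generic arrays every invariant degree is close to being of this form. Let $N_m$ be the group of arrays that vanish at all $(n,j)$ with $n,j<m$. Let $e_{n,j}$ be the array whose only nonzero entry is at $(n,j)$.

\begin{lemma}\label{lem:inv} Let $V\oplus\tilde V$ be generic over $X$, and let $\Phi$ be an $r$-functional such that the degree of $\Phi(V,X)$ is invariant over $\dg x$. Then there are $m$ and $S\subseteq\omega$ such that, for all $v,v^*\in V+N_m$, the sets $\Phi(v,X)$ and $\Phi(v^*,X)$ are total and
$$\Phi(v,X)=\Phi(v^*,X)\iff v|S=v^*|S.$$ \end{lemma}
\begin{proof} We omit $X$ from the notation. Let $\tilde\Phi(\tilde V)$ represent the witness $\tilde{\dg w}$. By Lemma \ref{lem:persist} there is an $N=N_m$ such that the reductions in the definition of invariance work on all of $(V+N)\times(\tilde V+N)$. Let
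$$H=\{\delta\in N\mid \Phi(v+\delta)=\Phi(v)\text{ for some }v\in V+N\}.$$

Suppose $\delta\in H$, with witness $v$, and $T\delta\in N$. The pairs $(v,\tilde V)$ and $(v+\delta,\tilde V+T\delta)$ give the same values to $\Phi(v)$ and to $Tv+\tilde v$. Hence $\tilde\Phi(\tilde V)=\tilde\Phi(\tilde V+T\delta)$. Now for any $u\in V+N$, the pairs $(u,\tilde V)$ and $(u+T\delta,\tilde V+T\delta)$ have the same sum and give the same value to $\tilde\Phi$. Hence $\Phi(u+T\delta)=\Phi(u)$.

Taking $T=I$, we see that $H$ is a closed subgroup of $N$, and that $\Phi(v)=\Phi(v^*)$ iff $v+v^*\in H$. We also see that $H$ is closed under $R$ and $P$, which map $N$ into itself, and under $L$ whenever the result is in $N$.

Let $S$ be the set of $n$ such that every member of $H$ vanishes on column $n$. Suppose $n\notin S$, and take $\delta\in H$ with $\delta(n,j)=1$. Choose $b>a\geq j$, both of the form $2^{\langle n,i\rangle}$. Since $b-a$ is a difference of powers of $2$ in only one way,
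$$PR^{b-a}PR^{a-j}\delta=e_{n,b}.$$
So $e_{n,b}\in H$. Applying $R$ and $L$, we find that $H$ contains every $e_{n,j'}$ that lies in $N$. As $H$ is a closed subgroup, $H=\{\delta\in N\mid\delta|S=0\}$. \end{proof}

The conclusion remains true if $m$ is increased. We call $S$ the set of columns \emph{read by} $\Phi$.

\begin{cor}\label{cor:inv} Let $V\oplus\tilde V$ be generic and let $\dg w$ be invariant. Then there is a c.e.\ set $S$ such that $\dg v_n\leq\dg w$ for $n\in S$, and $\dg w\leq\dg v_{\neg n}$ for $n\notin S$. The minimal nonzero invariant degrees are exactly the $\dg v_n$, and $\dg v_{\neg n}$ is the greatest invariant degree that is not above $\dg v_n$. \end{cor}
\begin{proof} Let $\Phi(V)\in\dg w$, take $m$ and $S$ from the lemma, and let $v^\circ$ be a computable member of $V+N_m$. Then $n\in S$ iff $\Phi(v^\circ+e_{n,m})\neq\Phi(v^\circ)$, so $S$ is c.e.

Let $n\in S$. By compactness, for each $j$ there is a $k$ such that $\Phi(v)\res k$ determines $v(n,j)$ for $v\in V+N_m$. We can find $k$ by searching, so $V_n\leq_{tt}\Phi(V)$. If $n\notin S$, we can replace $V_n$ by $v^\circ_n$ without changing $\Phi(V)$. If $S=\es$ then $\Phi(V)=\Phi(v^\circ)$ is computable.

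The last sentence follows, since $\dg v_n$ and $\dg v_{\neg n}$ are invariant and $\dg v_n\not\leq\dg v_{\neg n}$. \end{proof}

By coding a set together with its complement, we get a bound on the use.

\begin{definition} We say $\dg x$ \emph{carries} $Y$ if there are $\dg w_0$ and $\dg w_1$, invariant over $\dg x$, such that $\dg v\leq\dg x\vee\dg w_0\vee\dg w_1$, and $\dg w_i\leq\dg x\vee\dg v_{\neg n}$ whenever $Y(n)\neq i$. \end{definition}

\begin{lemma}\label{lem:carry} If $Y\leq_r X$ then $\dg x$ carries $Y$. The converse holds if $V\oplus\tilde V$ is generic over $X$. \end{lemma}
\begin{proof} For the first statement we use the degrees of $V|\overline Y$ and $V|Y$.

For the converse, let $\Phi_i(V,X)\in\dg w_i$. If $Y(n)\neq i$, then Lemma \ref{lem:persist} shows that near $V$ the value of $\Phi_i(v,X)$ does not depend on column $n$. So $\Phi_i$ does not read this column. Choose $m$ so large that Lemma \ref{lem:inv} holds for both $\Phi_i$, and that a single $r$-functional computes $v$ from $X$, $\Phi_0(v,X)$ and $\Phi_1(v,X)$ for all $v\in V+N_m$. Let $u(n)$ be its use bound at the entry $(n,m)$, and let $v^\circ\in V+N_m$ be computable.

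Adding $e_{n,m}$ to $v^\circ$ must change one of the $\Phi_i(v^\circ,X)$ below $u(n)$, and it can only change the one with $i=Y(n)$. This gives an $r$-reduction of $Y$ to $X$. \end{proof}

\section{Isomorphisms}

To remove the parameters from our coding, we must show that it cannot be imitated by a different choice of parameters. This is the purpose of the next theorem.

\begin{theorem}\label{thm:iso} Let $\pi\colon\D_r(\I)\to\D_s(\J)$ be an isomorphism. Suppose either that $r=s=tt$ and both ideals contain $\es'$, or that both are jump ideals. Then $r=s$, $\I=\J$, and $\pi$ is the identity. \end{theorem}

We take $O=\es$ in the first case and $O=\es'$ in the second. For the next two lemmas we fix
\begin{itemize}
\item a generic set $K\in\J$,
\item a set $B\in\pi^{-1}(\deg_s(K\oplus O))$, and
\item a set $X\in\I$ that is generic over $B$.
\end{itemize}
Let $\dg y=\pi(\deg_r X)$. Our aim is to show that $\deg_s X\leq\dg y$.

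For the proof, we code members of $\dg y$ into the columns of $K$, by means of finitely many inequalities between degrees. Under $\pi^{-1}$ these become reductions with oracle $X\oplus B$, and so they continue to hold when $X$ is moved slightly. Applying $\pi$ again, we obtain new solutions to the same inequalities. A new solution may no longer code a single tuple of sets, but it still codes a nonempty closed class of them.

Let $\Lambda_0$ be the set of $m$-tuples $\rho=(\rho_1,\ldots,\rho_m)$ of binary strings of equal length, ordered by extension. For a tree $\T\subseteq\Lambda_0$, let $[\T]\subseteq(2^\omega)^m$ be its class of paths.

\begin{lemma}\label{lem:transfer} Let $\Gamma_1,\ldots,\Gamma_m$ be $tt$-functionals and let $Y_i\in\pi(\deg_r\Gamma_i(X))$. Let $\T\leq_{tt}O$ be a tree with $Y=(Y_1,\ldots,Y_m)\in[\T]$. Then there is a neighborhood $\U$ of $X$, and for each $x\in\U$ with $x\leq_{tt}X$ a nonempty class $F(x)\subseteq[\T]$, whose projections $F_i(x)$ satisfy the following.
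\begin{enumerate}
\item $F_i(x)$ depends only on $\Gamma_i(x)$.
\item $F_i(X)=\{Y_i\}$.
\item If $\Gamma_1(x)$ is computable then $F_1(x)$ has a computable member.
\end{enumerate}\end{lemma}
\begin{proof} Degrees in this proof are $s$-degrees unless we say otherwise. Let $\Lambda$ be the disjoint union of $\Lambda_0$ and copies $\Lambda_1,\ldots,\Lambda_m,\Lambda_*$ of $2^{<\omega}$. We view $K$ as an array with a column $K_a$ for each $a\in\Lambda$. We split each $K_a$ computably into infinite subcolumns $K_a^{[b]}$ for $b\in\Lambda$. Let $\dg k_S$ be the degree of $K|S$, and let $\dg c=\dg y\vee\deg O$.

\emph{Step 1: Supports.} If $(G_0,G_1,G_2)$ is the image of $K$ under a computable homeomorphism, then
\begin{equation}\label{eq:indep}
(\dg c\vee\dg g_0\vee\dg g_1)\wedge(\dg c\vee\dg g_0\vee\dg g_2)=\dg c\vee\dg g_0\quad\text{and}\quad\dg g_1\not\leq\dg c\vee\dg g_0\vee\dg g_2.
\end{equation}
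Indeed, with $\deg O$ in place of $\dg c$ this is Corollary \ref{cor:indep}, and all the degrees involved are then below $\deg(K\oplus O)$. We apply $\pi^{-1}$, join with $X$ using Lemma \ref{lem:meet}, and apply $\pi$.

For $\dg w\leq\dg c\vee\dg k$, let
$$\supp(\dg w)=\{a\in\Lambda\mid\dg w\not\leq\dg c\vee\dg k_{\Lambda\setminus\{a\}}\}.$$
By (\ref{eq:indep}), if $\dg k_{\{a\}}\leq\dg w$ then $a\in\supp(\dg w)$. By (\ref{eq:indep}) and induction, if a finite set $E$ is disjoint from $\supp(\dg w)$ then $\dg w\leq\dg c\vee\dg k_{\Lambda\setminus E}$.

\emph{Step 2: Links.} Let $i\neq j$, and let $E$ computably assign to each $a\in\Lambda_i$ a nonempty finite set $E(a)\subseteq\Lambda_j$. Let $\dg l_E$ be the degree of the family
$$\langle K_a+K_b^{[a]}\mid a\in\Lambda_i,\ b\in E(a)\rangle.$$
Suppose that $\dg w\leq\dg c\vee\dg k_{\Lambda_i}$, $\dg u\leq\dg c\vee\dg k_{\Lambda_j}$, and $\dg w\leq\dg c\vee\dg u\vee\dg l_E$. We claim that if $a\in\supp(\dg w)$ then $E(a)$ meets $\supp(\dg u)$.

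Suppose $E(a)$ does not meet $\supp(\dg u)$. Let $G_1=K_a$, let $G_2$ be the join of the sets $K_a+K_b^{[a]}$ for $b\in E(a)$, and let $G_0$ consist of all of $K$ other than $K_a$ and these subcolumns $K_b^{[a]}$. The finite set $\{a\}\cup E(a)$ is disjoint from $\supp(\dg u)$, so $\dg u\leq\dg c\vee\dg g_0$. Since $\dg l_E\leq\dg g_0\vee\dg g_2$, we get $\dg w\leq\dg c\vee\dg g_0\vee\dg g_2$. Since $\dg k_{\Lambda_i}\leq\dg g_0\vee\dg g_1$, we get $\dg w\leq\dg c\vee\dg g_0\vee\dg g_1$. By (\ref{eq:indep}), $\dg w\leq\dg c\vee\dg g_0$, so $a\notin\supp(\dg w)$. This proves the claim.

\emph{Step 3: Coding $Y$.} For $1\leq i\leq m$, $\rho\in\Lambda_0$ and $\sigma\in\Lambda_i$, let
$$E_i(\rho)=\{\rho_i\}\subseteq\Lambda_i,\qquad E^i(\sigma)=\{\rho\in\Lambda_0\mid\rho_i\supset\sigma,\ |\rho_i|=|\sigma|+1\}.$$
Let $\dg w_0$, $\dg w_i$ and $\dg w_*$ be the degrees of
$$K|\{\rho\in\Lambda_0\mid\rho\subset Y\},\quad K|\{\sigma\in\Lambda_i\mid\sigma\subset Y_i\},\quad K|\{\sigma\in\Lambda_*\mid\sigma\subset Y_1\},$$
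respectively. Let $\epsilon\in\Lambda_0$ be the tuple of empty strings. Since each $\dg y_i\leq\dg y$, we have the following inequalities.
\begin{enumerate}
\item[(a)] $\dg k_{\{\epsilon\}}\leq\dg w_0\leq\dg y\vee\dg k_\T$.
\item[(b)] $\dg w_i\leq\dg y_i\vee\dg k_{\Lambda_i}$.
\item[(c)] $\dg w_0\leq\dg y\vee\dg w_i\vee\dg l_{E_i}$ and $\dg w_i\leq\dg y\vee\dg w_0\vee\dg l_{E^i}$.
\item[(d)] The inequalities saying that $\dg w_*$ witnesses that $\dg w_1$ is invariant over $\dg y_1$, where $V$ and $\tilde V$ consist of the columns in $\Lambda_1$ and in $\Lambda_*$.
\end{enumerate}
For (c), note that whenever $Y$ selects the column $a$ on the left, it selects some $b\in E(a)$ on the right, and $K_a=(K_a+K_b^{[a]})+K_b^{[a]}$.

\emph{Step 4: Moving $X$.} Apart from $\dg y$, the $\dg y_i$ and the $\dg w$'s, every degree in (a)--(d) is below $\deg(K\oplus O)$. Its preimage under $\pi$ is therefore represented by a set $r$-reducible to $B$. The preimages of $\dg y$ and $\dg y_i$ are represented by $X$ and $\Gamma_i(X)$. Those of $\dg w_0$, $\dg w_i$ and $\dg w_*$ are represented by sets
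$$\Phi_0(X,B),\qquad\Phi_i(\Gamma_i(X),B),\qquad\Phi_*(\Gamma_1(X),B),$$
for suitable $r$-functionals. Once we choose a reduction witnessing each inequality, (a)--(d) become finitely many equations between $r$-functionals of $X\oplus B$. By Lemma \ref{lem:persist}, they hold for all $x$ in some neighborhood $\U$ of $X$.

Let $x\in\U$ with $x\leq_{tt}X$. We substitute $x$ for $X$ in the three sets displayed above, and let $\dg w_0(x)$, $\dg w_i(x)$ and $\dg w_*(x)$ be the images under $\pi$ of the resulting $r$-degrees. They satisfy (a)--(d), with $\pi(\deg_r x)$ in place of $\dg y$ and $\pi(\deg_r\Gamma_i(x))$ in place of $\dg y_i$. All of these replacements are below $\dg c$.

\emph{Step 5: Verification.} Let $S_i(x)=\supp(\dg w_i(x))$ for $0\leq i\leq m$. By (a) and $\T\leq_{tt}O$, we have $\epsilon\in S_0(x)\subseteq\T$. By (b), $S_i(x)\subseteq\Lambda_i$ for $i\geq1$. By (c) and Step 2,
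\begin{itemize}
\item if $\rho\in S_0(x)$ then $\rho_i\in S_i(x)$, and
\item if $\sigma\in S_i(x)$ then there is a $\rho\in S_0(x)$ such that $\rho_i$ properly extends $\sigma$.
\end{itemize}
So $S_0(x)$ is infinite, $S_i(x)$ is nonempty, and every member of $S_i(x)$ has a proper extension in $S_i(x)$.

Let $F(x)$ be the class of tuples all of whose initial segments have extensions in $S_0(x)$. By K\"onig's lemma it is a nonempty subclass of $[\T]$. By compactness and the two properties above, $F_i(x)$ is the class of sets all of whose initial segments have extensions in $S_i(x)$.

Now (1) holds because $\dg w_i(x)$ depends only on $\Gamma_i(x)$. Next, $\dg w_i(X)=\dg w_i$, so $S_i(X)$ contains only initial segments of $Y_i$. This gives (2). Finally, suppose $\Gamma_1(x)$ is computable. By (d), $\dg w_1(x)$ is invariant over $\dg 0$. By Corollary \ref{cor:inv} and Step 1, its support $S_1(x)$ is c.e. So we can compute a strictly increasing chain of strings in $S_1(x)$, and its union lies in $F_1(x)$. This gives (3). \end{proof}

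We now use the lemma to decode $X$. We replace one column of $X$ by a computable set. By (3), this change can be matched by a change in $Y$ that is computable from $Y$. We then move the change to column $n$, following it on the side of $Y$, and use it to test the $n$-th bit of $X$.

\begin{lemma}\label{lem:decode} $\deg_s X\leq\dg y$. \end{lemma}
\begin{proof} We write $X$ as a triple $(A,U,\tilde U)$, where $A$ is one half of $X$ and the other half is split into arrays $U$ and $\tilde U$. Either half can play the role of $A$, so it suffices to show that $\deg_s A\leq\dg y$.

Let $U^\to$ be $U$ with every column moved one place to the right and a zero column put first. Define $X_i=\Gamma_i(X)$ by
$$\begin{array}{lll}
X_1=U_0,& X_2=U|(\omega\setminus\{0\}),& X_3=U,\\
X_4=\tilde U,& X_5=U+\tilde U,& X_6=U^\to+\tilde U,\\
X_7=A,& X_8=U|A,& X_9=U|\overline A.
\end{array}$$
Choose $Y_i\in\pi(\deg_r X_i)$. For each triple with $X_k\leq_{tt}X_i\oplus X_j$, choose an $s$-functional $\Psi_{ijk}$ such that $\Psi_{ijk}(Y_i,Y_j)=Y_k$. Let $\T$ consist of the tuples $\rho$ such that, for all these triples, $\Psi_{ijk}(\rho_i,\rho_j)(n)$ converges to $\rho_k(n)$ whenever $n$ and its use bound are less than the length of $\rho$. Then $\T\leq_{tt}O$, and $[\T]$ is the class of tuples that satisfy all the equations. Let $\U$ and $F$ be given by Lemma \ref{lem:transfer}. By parts (1) and (2) of that lemma we have the following rule.
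\begin{quote}
If $\Gamma_j(x)=X_j$ and $z\in F_i(x)$, then $\Psi_{ijk}(z,Y_j)$ is total and belongs to $F_k(x)$. If $\Psi_{kji}$ is also among our functionals, then it recovers $z$ from this set and $Y_j$.
\end{quote}

Choose $\ell$ such that changing $U$ and $\tilde U$ only in rows $\geq\ell$ does not take us out of $\U$. Let $\delta$ be $U_0$ with its first $\ell$ bits changed to zero. Let $\delta^n$ be the array with $\delta$ in column $n$ and zeros elsewhere, and let
$$x_{n,n'}=(A,\ U+\delta^n,\ \tilde U+\delta^{n'}).$$
These points lie in $\U$ and are $tt$-reducible to $X$. The set $\Gamma_1(x_{0,0})$ is finite, so there is a computable $z\in F_1(x_{0,0})$. Since $X_1$ is not computable, neither is $Y_1$. Fix $t$ with $z(t)\neq Y_1(t)$.

We have $\Gamma_2(x_{0,0})=X_2$, $\Gamma_6(x_{n,n+1})=X_6$, and $\Gamma_5(x_{n,n})=X_5$. So the rule and part (1) let us define inductively
\begin{align*}
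u_0&=\Psi_{123}(z,Y_2)\in F_3(x_{0,0}),\\
\tilde u_n&=\Psi_{364}(u_n,Y_6)\in F_4(x_{n,n+1})=F_4(x_{n+1,n+1}),\\
u_{n+1}&=\Psi_{453}(\tilde u_n,Y_5)\in F_3(x_{n+1,n+1}),
\end{align*}
where the second line uses $F_3(x_{n,n})=F_3(x_{n,n+1})$. Take a tuple in $F(x_{n,n})$ with third coordinate $u_n$. Its seventh coordinate is $Y_7$, so its last two coordinates are
$$p_n=\Psi_{378}(u_n,Y_7)\quad\text{and}\quad q_n=\Psi_{379}(u_n,Y_7).$$
If $A(n)=0$ then $\Gamma_8(x_{n,n})=X_8$, so $p_n=Y_8$. If $A(n)=1$ then $\Gamma_9(x_{n,n})=X_9$, so $q_n=Y_9$.

Each of these steps can be reversed. Starting from $(p_n,q_n)$, we apply $\Psi_{893}$, then $n$ rounds of $\Psi_{354}(\cdot,Y_5)$ followed by $\Psi_{463}(\cdot,Y_6)$, and then $\Psi_{321}(\cdot,Y_2)$. The result is $z$. The same composition applied to $(Y_8,Y_9)$ gives $Y_1$. Its use on input $t$ is bounded by a computable function $h(n)$. Hence $(p_n,q_n)$ differs from $(Y_8,Y_9)$ below $h(n)$, and so
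$$A(n)=1\iff p_n\res h(n)\neq Y_8\res h(n).$$
Since $z$ is computable, $p_n$ is obtained from the $Y_i$ by a composition of $s$-functionals, uniformly in $n$. Thus $A\leq_s Y_1\oplus\cdots\oplus Y_9$, and the degree of this join is below $\dg y$. \end{proof}

We still have to choose $K$ so that $\I$ contains enough sets generic over $B$. This is not automatic among the $\Delta^0_2$ sets, since $B$ might compute $\es'$.

\begin{lemma}\label{lem:low} The set $K$ can be chosen so that $(B\oplus O)'\in\I$. \end{lemma}
\begin{proof} For jump ideals any generic $K\leq_T\es''$ will do. So assume $r=s=tt$ and $O=\es$.

Let $Z\in\pi(\deg_{tt}\es')$, so that $Z$ is not computable. By (G2) there is a $1$-generic $K\leq_T\es'$ with $Z\not\leq_T K$. Suppose that $\es'\leq_T B$. By Proposition \ref{prop:slow}, $\deg_{tt}\es'$ is below a join of three degrees slow over $\dg b$. Then $\dg z$ is below a join of three degrees slow over $\dg k$, so $Z\leq_T K$ by the same proposition. This is a contradiction.

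Hence by (G3) there is an $X\in\I$ generic over $B$. By Lemma \ref{lem:decode}, $X\in\J$ and $\pi^{-1}(\dg x)\leq\dg x$. We now start again with $X$ in the role of $K$. The new $B$ satisfies $B\leq_{tt}X$, so $B'\leq_T X\oplus\es'\in\I$ by (G2). \end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}] Choose $K$ and $B$ as in Lemma \ref{lem:low}, and let $Z\in\I$. Let $G\in\I$ be any set such that $G$ and $G+Z$ are generic over $B$; by Lemma \ref{lem:sum} there is one. Applying Lemma \ref{lem:decode} to both sets gives
$$\deg_s Z\leq\pi(\deg_r G)\vee\pi(\deg_r(G+Z))=\pi(\deg_r(Z\oplus G)).$$
So $Z\in\J$, and $\pi^{-1}(\deg_s Z)\leq\deg_r(Z\oplus G)$ for every such $G$. By the last part of Lemma \ref{lem:sum}, $\pi^{-1}(\deg_s Z)\leq\deg_r Z$.

We have shown that $\I\subseteq\J$, and that $Z\leq_s Y$ whenever $Y\in\pi(\deg_r Z)$. The same argument for $\pi^{-1}$ gives $\J\subseteq\I$ and $Y\leq_r Z$. If $r=s$, we conclude that $\pi$ is the identity. If $r\neq s$, we may assume $r=tt$, and then $\pi(\deg_{tt}Z)=\deg_{bT}Z$ for all $Z\in\I$. This map is not injective, since there is a c.e.\ set that is $bT$-complete but not $tt$-complete \cite{Odi}. \end{proof}

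\section{Definability}

We say $\D_r(\I)$ is \emph{biinterpretable} with $(\omega,\I)$ if it interprets $(\omega,\I)$ without parameters, in such a way that the map taking a code for a set to the degree of that set is definable without parameters.

\begin{theorem}\label{thm:main} Let $\I$ be $r$-suitable. Then $\D_r(\I)$ is biinterpretable with $(\omega,\I)$. A relation on $\D_r(\I)$ is definable without parameters iff it is induced by a degree invariant relation definable without parameters in $(\omega,\I)$. The translation of formulas does not depend on $\I$. \end{theorem}

We first carry out the interpretation with parameters. Let $O=\es$ if $r=tt$, and $O=\es'$ if $r=bT$. Fix a generic $K=V\oplus\tilde V\leq_T O'$. Then $(K\oplus O)'\in\I$, so Lemma \ref{lem:sum} applies with $B=K$.

\emph{Numbers.} By Corollary \ref{cor:inv}, the set $\{\dg v_n\mid n\in\omega\}$ and the map $\dg v_n\mapsto\dg v_{\neg n}$ are definable from $\dg v$, $\tilde{\dg v}$ and the $\dg d_T$. We let $\dg v_n$ stand for $n$. By Corollary \ref{cor:indep}, applied to $\tilde V_n$, the rest of $\tilde V$, and $V+\tilde V$, we have $\tilde{\dg v}_n=(\dg v_n\vee\dg d_I)\wedge\tilde{\dg v}$.

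For a computable function $f$, let $E_f$ be the array with $n$-th column $V_{f(n)}+\tilde V_n$. Then $V\oplus E_f$ is generic, so
$$\tilde{\dg v}_n\leq\dg v_m\vee\dg e_f\iff\dg v_{f(n)}\leq\dg v_m\vee\dg e_f\iff f(n)=m.$$
Thus $f$ is definable from the parameter $\dg e_f$. We use the four functions taking $\langle a,b\rangle$ to $a$, $b$, $a+b$ and $ab$. These define addition and multiplication on the $\dg v_n$.

\emph{Sets.} A pair of degrees \emph{codes} the set of $n$ such that $\dg v_n$ is below exactly one of the two. Every $Z\in\I$ is coded. To see this, take $G\in\I$ with $G$ and $G+Z$ generic over $K$. By (G1), $K$ is generic over $G$, so $V_n\leq_r V|G$ iff $n\in G$. The same holds for $G+Z$. So the degrees of $V|G$ and $V|(G+Z)$ code $Z$. There may also be coded sets outside $\I$.

Let $\dg q_0$ be the tuple of all the parameters used so far, together with a code for $K$. Any arithmetical property of $K$ and other coded sets can be expressed using $\dg q_0$. So can the relation ``$\dg x$ carries $Y$'', for coded $Y$.

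\emph{Degrees.} We say $\dg x$ \emph{names} a coded set $G$ if $G$ is generic over $K$, and the coded sets carried by $\dg x$ are exactly the coded sets $r$-reducible to $G$. For coded $Z$, consider the degrees $\dg g\vee\dg h$ such that, for some coded $G$, $\dg g$ names $G$ and $\dg h$ names $G+Z$. We let $\theta(Z)=\dg z$ if there is at least one such degree and $\dg z$ is the greatest lower bound of them all.

\begin{lemma}\label{lem:theta} The domain of $\theta$ is $\I$, and $\theta(Z)=\deg_r Z$ for all $Z\in\I$. \end{lemma}
\begin{proof} Let $G$ be coded and generic over $K$. By (G1), $K$ is generic over every set $r$-reducible to $G$. If $G\in\I$, then $\deg_r G$ names $G$ by Lemma \ref{lem:carry}.

Conversely, suppose $\dg x$ names $G$, and let $X\in\dg x$. Then $X$ is coded and is carried by $\dg x$, so $X\leq_r G$. Hence $K$ is generic over $X$. Since $\dg x$ also carries $G$, Lemma \ref{lem:carry} gives $G\leq_r X$. So $G\in\I$ and $\dg x=\deg_r G$.

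The degrees in the definition of $\theta(Z)$ are therefore those of $Z\oplus G$, where $G$ and $G+Z$ are in $\I$ and generic over $K$. If there is one then $Z\in\I$. If $Z\in\I$, then by Lemma \ref{lem:sum} there is one, and their greatest lower bound is $\deg_r Z$. \end{proof}

We now remove the parameters. We will say in first-order terms that the interpreted degree structure is isomorphic to the real one, and then apply Theorem \ref{thm:iso}.

\begin{proof}[Proof of Theorem \ref{thm:main}] For any tuple $\dg q$ of the same length as $\dg q_0$, the formulas above define a candidate model of arithmetic $M_{\dg q}$, a family of coded subsets of it, and a partial map $\theta_{\dg q}$ from coded sets to degrees. Let $\mathrm{PA}^-$ be the finite theory of the nonnegative parts of discretely ordered rings. We call $\dg q$ \emph{correct} if the following hold.
\begin{enumerate}
\item[(C1)] $M_{\dg q}\models\mathrm{PA}^-$.
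\item[(C2)] For every $\dg q^*$ satisfying (C1) and every $n\in M_{\dg q}$, there is a coded array $C$ such that $i\mapsto\theta_{\dg q}(C_i)$ is a map from $\{i\in M_{\dg q}\mid i\leq n\}$ to $M_{\dg q^*}$ which preserves zero and successor.
\item[(C3)] The domain $\J_{\dg q}$ of $\theta_{\dg q}$ is an $r$-suitable Turing ideal, and $\theta_{\dg q}$ induces an isomorphism from $\D_r(\J_{\dg q})$ onto the whole partial order.
\end{enumerate}
Here the notions of computability theory are expressed by their usual arithmetical definitions in $M_{\dg q}$. So correctness is a first-order property of $\dg q$.

The tuple $\dg q_0$ is correct by Lemma \ref{lem:theta}. For (C2), we let $C$ be a finite join of representatives of the first $n+1$ elements of $M_{\dg q^*}$.

Let $\dg q$ be correct, and apply (C2) with $\dg q^*=\dg q_0$. If $n\in M_{\dg q}$ were nonstandard, the images of $n,n-1,n-2,\ldots$ would form an infinite descending sequence in $M_{\dg q_0}$. So $M_{\dg q}$ is standard, and (C3) has its intended meaning. By Theorem \ref{thm:iso}, $\J_{\dg q}=\I$ and $\theta_{\dg q}(Z)=\deg_r Z$ for all $Z\in\I$.

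Thus every correct tuple interprets $(\omega,\I)$ together with its degree map. For correct $\dg q$ and $\dg q^*$, the maps in (C2) uniformly define the isomorphism from $M_{\dg q}$ to $M_{\dg q^*}$. Identifying corresponding numbers and sets gives an interpretation without parameters.

Suppose a degree invariant relation is defined in $(\omega,\I)$ by $\psi$. The induced relation holds of $\dg x_1,\ldots,\dg x_k$ iff there are a correct $\dg q$ and sets $Z_i\in\J_{\dg q}$ such that $\theta_{\dg q}(Z_i)=\dg x_i$ for all $i$ and $(M_{\dg q},\J_{\dg q})\models\psi(Z_1,\ldots,Z_k)$. The converse holds because $\leq_r$ is arithmetical. \end{proof}

The relation $Y\equiv_r A^b$ is arithmetical, and it is degree invariant by \cite{AC}. The same is true of $Y\leq_T A$ and $Y\equiv_r A'$. So we obtain the following.

\begin{cor}\label{cor:jump} There is a formula in the language of partial orders that defines the bounded jump in $\D_{bT}$, and in $\D_{bT}(\I)$ for every jump ideal $\I$. There is also one that defines it in $\D_{tt}(\I)$ for every Turing ideal $\I$ containing $\es'$. Turing reducibility is definable in all of these structures, and the Turing jump is definable when $\I$ is a jump ideal. \end{cor}

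Quantifiers over $\Delta^0_2$ sets can be replaced by quantifiers over their indices. This gives the local form of the theorem.

\begin{cor} The truth-table degrees of the $\Delta^0_2$ sets are biinterpretable with first-order arithmetic. Every element of this structure is definable, so it is rigid. The bounded jump, $bT$ reducibility, the c.e.\ degrees, and for each $n\geq1$ the degrees of the $\omega^n$-c.e.\ sets are definable in it without parameters. \end{cor}

Finally, the two reducibilities can be told apart by a sentence.

\begin{cor} $\D_{tt}$ and $\D_{bT}$ are not elementarily equivalent. \end{cor}
\begin{proof} Consider the sentence saying that there is a tuple $\dg q$, correct in the sense defined for $r=tt$, such that $\J_{\dg q}$ is a jump ideal. It is true in $\D_{tt}$. Suppose it were true in $\D_{bT}$. The formulas defining $M_{\dg q}$ are the same for both reducibilities, so (C2) again shows that $M_{\dg q}$ is standard. Then $\D_{tt}(\J_{\dg q})$ would be isomorphic to $\D_{bT}$, contradicting Theorem \ref{thm:iso}. \end{proof}

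\section{Further Study}

We have not shown that the $bT$ degrees of the $\Delta^0_2$ sets are biinterpretable with arithmetic. The difficulty is that a $bT$-functional may diverge on oracles close to the one we care about. We dealt with this by taking $O=\es'$, and no $\Delta^0_2$ set is generic in that sense.

Our ideals are closed under Turing reducibility. It would be interesting to know whether the bounded jump is definable in every ideal of $tt$ or $bT$ degrees that is closed under it. The first case to consider is the ideal generated by the sets $\es^{nb}$. We also do not know whether the $tt$ degrees below $\es'$ are rigid.

Finally, our definition of the bounded jump goes through an interpretation of arithmetic. Proposition \ref{prop:slow} describes Turing reducibility to sets that compute $\es'$ without any coding. Is there an equally direct definition of the bounded jump?

\end{document}
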